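\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\Conf}{\mathcal C}
\newcommand{\Tree}{\mathcal T}
\newcommand{\Loc}{\mathcal O}
\newcommand{\HFa}{\widehat{HF}}
\newcommand{\Kh}{\widetilde{\mathrm{Kh}}}
\newcommand{\Sz}{\widetilde{\mathrm{Sz}}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\spinc}{\mathfrak s}
\newcommand{\q}{\mathfrak q}

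\title[Szab\'o's homology and branched double-covers]
{On Szab\'o's link homology and the Heegaard Floer homology of
branched double-covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Szab\'o defined a combinatorial link homology by adding higher
differentials to Khovanov's complex, and conjectured that it computes
the Heegaard Floer homology of the branched double-cover. We construct
a spectral sequence from the first group to the second, for every link.
This sharpens the rank bound of Ozsv\'ath and Szab\'o, and proves one of
the two inequalities in the conjecture. The differentials lower the
$\delta$-grading by at least three, so the two groups are isomorphic for
every link whose Khovanov homology has width at most three.
\end{abstract}

\maketitle

\section{Introduction}

Let $L\subset S^3$ be a link with a basepoint, and let $\Sigma(L)$ be its
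branched double-cover. Homology groups of links and Floer homology groups
have coefficients in $\F=\Z/2\Z$ unless we say otherwise. Ozsv\'ath and
Szab\'o~\cite{OS} constructed a spectral sequence from the reduced
Khovanov homology $\Kh(L)$ to $\HFa(-\Sigma(L))$, and deduced that
\begin{equation}\label{eq:OS}
\det(L)\leq \rk\HFa(\Sigma(L))\leq \rk\Kh(L).
\end{equation}

A good deal is now known about this spectral sequence. Its pages are link
invariants~\cite{Baldwin}, they are functorial~\cite{BHL}, and they can be
computed by bordered methods~\cite{LOT}. It has counterparts in monopole
and instanton homology~\cite{Bloom,Scaduto}, and Qiu and Ye~\cite{QY} have
recently lifted the monopole version to $\Z$, as predicted in~\cite{ORS}.
All of these spectral sequences start from a version of Khovanov homology.
The aim of this paper is to start from a smaller group.

In~\cite{Szabo}, Szab\'o wrote down explicit higher differentials on the
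Khovanov complex. The resulting reduced homology, which we denote by
$\Sz(L)$, is an invariant of the pointed link. It is the limit of a
spectral sequence beginning with $\Kh(L)$, and it inherits the grading
$\delta=q/2-h$. Szab\'o conjectured that his theory agrees with the
Heegaard Floer homology of the branched double-cover; in the reduced
setting, this says that
\begin{equation}\label{eq:Conj}
\Sz(L)\cong\HFa(-\Sigma(L)).
\end{equation}
Seed~\cite{Seed} gave extensive computational evidence, and
Saltz~\cite{Saltz} studied the two filtered complexes side by side. To our
knowledge, neither inequality between the two ranks has been established.
We prove the following.

\begin{theorem}\label{thm:Main}
For every pointed link $L\subset S^3$, there is a spectral sequence over a
field $\K$ of rational functions over $\F$, with
$$E^2\cong\Sz(L)\otimes\K,$$
which converges to $\HFa(-\Sigma(L))\otimes\K$. Its pages are
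$\delta$-graded. The differential $d^r$ lowers $\delta$ by $r$, and it
vanishes when $r$ is even.
\end{theorem}

A chain-level statement is given in Section~\ref{sec:Final}, where we also
deduce the next two corollaries. The first refines~\eqref{eq:OS}.

\begin{cor}\label{cor:Rank}
For every pointed link $L$,
$$\det(L)\leq\rk\HFa(\Sigma(L))\leq\rk\Sz(L)\leq\rk\Kh(L).$$
In particular, if $\rk\Sz(L)=\det(L)$, then $\Sigma(L)$ is an $L$-space
over $\F$.
\end{cor}

\begin{cor}\label{cor:Width}
Suppose that no two $\delta$-gradings in the support of $\Sz(L)$ differ by
an odd number greater than one. Then $\Sz(L)\cong\HFa(-\Sigma(L))$ as
vector spaces. This holds whenever $\Kh(L)$ is supported in three
consecutive $\delta$-gradings, and whenever $L$ has Turaev genus at most
two.
\end{cor}

The torus knot $T_{3,5}$ illustrates the gain. Its branched double-cover
is the Poincar\'e sphere, so $\HFa$ has rank one, while $\Kh$ has rank
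seven. This knot is also the pretzel knot $P(-2,3,5)$, of Turaev genus
one, and so the new upper bound is sharp for it.

The proof does not compare Szab\'o's differentials with counts of
holomorphic polygons. Instead, we twist both cubes of resolutions in a way
which leaves their homology unchanged, but makes every disconnected
resolution acyclic. What remains on each side is a complex generated by
the spanning trees of the black graph. On Szab\'o's side, the
$\delta$-grading forces the differential to come from two-dimensional
faces. It then turns out to be the leading term of the differential on the
Floer side.

Two earlier constructions underlie this argument. The twisted spanning
tree spectral sequence for $\HFa(\Sigma(L))$, the formula for its first
differential, and the vanishing of the next one are due to Baldwin,
Ozsv\'ath and Szab\'o. Their work is unpublished, as far as we know; it is
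described by Kriz and Kriz~\cite{KK}, who proved that the homology of the
first differential is a link invariant (see also~\cite{EK}, and
compare~\cite{BL}). In Section~\ref{sec:Floer} we give a proof of the
version that we need, in which the twisting is trivial on $\Sigma(L)$ even
when $\det(L)=0$. On the combinatorial side, Roberts~\cite{Roberts}
twisted Khovanov's complex so as to obtain a spanning tree model, and
Jaeger~\cite{Jaeger} showed, by moving weights past crossings, that for
knots this model computes Khovanov homology. We follow their strategy.
What is new here is the twisting of Szab\'o's complex, the proof that it
does not change the homology, and the resulting identification of $\Sz(L)$
with the homology of the Baldwin--Ozsv\'ath--Szab\'o differential.

\subsection{Further remarks}
We do not prove~\eqref{eq:Conj} for all links. By Theorem~\ref{thm:Main},
it is equivalent to the collapse of our spectral sequence at $E^2$. This
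is a version of the collapse question for the twisted spectral sequence
raised in~\cite{KK}. Nor do we identify the intermediate pages of
Szab\'o's spectral sequence with those of~\cite{OS}.

Szab\'o stated his conjecture for the unreduced theory, with
$\Sigma(L)\#(S^1\times S^2)$ in place of $\Sigma(L)$. Our results hold for
split links, so they apply to that version as well: add a distant unknot
to $L$, and place the basepoint on it.

\subsection{Organization}
Section~\ref{sec:Szabo} recalls the properties of Szab\'o's complex which
we use. The twisted complex is constructed in Section~\ref{sec:Marks}. In
Section~\ref{sec:Trees} we show that it still computes $\Sz(L)$, and
reduce it to spanning trees. Section~\ref{sec:Floer} treats the twisted
link surgeries spectral sequence. The results stated above are proved in
Section~\ref{sec:Final}.

\section{Szab\'o's invariants}\label{sec:Szabo}

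Let $\D\subset S^2$ be a diagram of an oriented link $L$, with $n$
crossings, $n_+$ of them positive, and with a basepoint $p$ on an edge. For
$I\in\{0,1\}^n$, let $\D_I$ be the corresponding resolution, and let
$|I|=\sum_c I_c$. We use Khovanov's convention for the two smoothings. It
is opposite to that of~\cite{OS}, which accounts for the sign in
$-\Sigma(L)$.

Let $V(I)$ be the $\F$-vector space spanned by the labelings of the circles
of $\D_I$ by $1$ and $x$. For a circle $Z$, let $x_Z$ denote multiplication
of its label by $x$, with $x^2=0$. For a labeling $a$, let $\gr(a)$ be the
number of labels $1$ minus the number of labels $x$, and set
$$\delta(a)=\tfrac12\big(\gr(a)-|I|+n_+\big).$$

A {\em $k$-dimensional configuration} $\Conf$ consists of disjoint circles
in $S^2$, called {\em starting circles}, together with $k$ disjoint
oriented arcs which meet the circles exactly in their endpoints. Surgery
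along the arcs produces the {\em ending circles} and the dual arcs. The
{\em degree} of a starting (resp.\ ending) circle is the number of
endpoints of arcs (resp.\ dual arcs) on it. Circles of positive degree are
{\em active}. A {\em ladybug} is a two-dimensional configuration with one
active starting circle, on which the endpoints of the two arcs alternate;
we then call the arcs {\em linked}.

Szab\'o associates to $\Conf$ a linear map $F_\Conf$ from labelings of the
starting circles to labelings of the ending circles. We need only the
following facts, from~\cite[Sections 2--5]{Szabo}.

\begin{enumerate}
\item[(S1)] $F_\Conf$ is natural under orientation-preserving
diffeomorphisms of $S^2$. Inactive circles keep their labels and play no
other role. If the union of the arcs and the active starting circles is
disconnected, then $F_\Conf=0$.

\item[(S2)] $F_\Conf$ changes $\gr$ by $k-2$. If the starting circle
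through a point $P$ is labeled $x$, then so is the ending circle through
$P$, in every term of the output.

\item[(S3)] For $k=1$, $F_\Conf$ is Khovanov's merge or split map. A merge
multiplies the labels, and a split is given by
$1\mapsto 1\otimes x+x\otimes 1$ and $x\mapsto x\otimes x$.

\item[(S4)] For $k\geq2$, $F_\Conf=0$ unless $\Conf$ has one of five types
$A,B,C,D,E$.
\begin{itemize}
\item In types $A$ and $B$, every arc joins two different starting circles.
In type $C$, there is one active starting circle, and each arc on one side
of it is linked with each arc on the other side. Type $D$ is the mirror of
the dual of type $C$. In these four types, no starting or ending circle has
degree one.
\item $\Conf$ has type $E$ if and only if each pair of its arcs has type
$E$. In that case, one {\em central} starting circle meets all the arcs,
one central ending circle meets all the dual arcs, and all other active
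circles have degree one. On the active circles, $F_\Conf$ has a single
non-zero entry. The input has label $1$ on the central circle and $x$ on
the others, and the output has label $x$ on the central circle and $1$ on
the others.
\end{itemize}

\item[(S5)] Suppose that two arcs join a circle $Z$ to two other, distinct,
circles. If they lie on the same side of $Z$ and both point towards $Z$,
the pair has type $E$. Whichever sides they lie on, reversing one of the
arcs changes whether the pair has type $E$.

\item[(S6)] A ladybug does not have type $E$. Its map is $\lambda$ times
the identity, where $\lambda\in\F$ changes when one arc is reversed.
\end{enumerate}

Orient the surgery arc at each crossing of $\D$. A face $I<J$ of the cube
then determines a configuration $\Conf(I,J)$. Szab\'o proves that
$d=\sum_{I<J}F_{\Conf(I,J)}$ is a differential on $\bigoplus_I V(I)$. It
lowers $\delta$ by one. By (S2), the labelings in which the circle through
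$p$ is labeled $x$ span a subcomplex, the {\em reduced} complex, on which
we raise $\delta$ by $\frac12$. Its homology $\Sz(L)$ is a $\delta$-graded
invariant of the pointed link~\cite{Szabo,SSS}. Filtering by $|I|$ gives a
spectral sequence from $\Kh(L)$ to $\Sz(L)$, all of whose differentials
lower $\delta$ by one.

\section{Marked diagrams}\label{sec:Marks}

\subsection{The twisted differential}
Fix a commutative $\F$-algebra $R$ and a checkerboard coloring of $\D$.
Every resolution inherits a coloring, in which each circle has a black side
and a white side. A {\em mark} is a point $P\neq p$ on an edge of $\D$,
together with a {\em weight} $T_P\in R^\times$. Write $u_P=1+T_P$. For a
circle $Z$ in a resolution, let $w(Z)$ be the product of the weights of the
marks on $Z$.

Next to each mark $P$, draw a small circle $o_P$ in the adjacent black
region, and a short arc oriented from $o_P$ to $P$. Given $I\leq J$ and a
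set $S$ of marks, add these circles and arcs to $\Conf(I,J)$ for all
$P\in S$. The ending circles of the new configuration are still those of
$\D_J$. Labeling each $o_P$ by $x$ and applying Szab\'o's map, we obtain a
map $V(I)\to V(J)$. Let $d_S$ be the sum of these maps over all $I\leq J$,
with $d_\emptyset=d$.

\begin{defn}
The complex $C(\D)$ of the marked diagram is $\bigoplus_I V(I)\otimes R$,
with the differential
$$\partial=\sum_S\Big(\prod_{P\in S}u_P\Big)\,d_S .$$
\end{defn}

If a configuration of dimension at least two contains a short arc, then
$o_P$ has degree one. By (S4), it can then contribute only if it has type
$E$, and the circle through $P$ is its central circle. We use this
repeatedly.

\begin{prop}\label{prop:Twisted}
The map $\partial$ has the following properties.
\begin{enumerate}
\item We have $\partial^2=0$. Moreover, $\partial$ lowers $\delta$ by one
and preserves the reduced submodule.
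\item The component of $\partial$ from $V(I)\otimes R$ to itself is
$\sum_Z(1+w(Z))\,x_Z$.
\item Two marks on the same edge may be replaced by one mark with the
product weight. A mark of weight $1$ may be erased.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P\in S$. Then $d_S$ kills every labeling in which the circle through
$P$ is labeled $x$. This follows from (S3) if the short arc at $P$ is the
only arc, and from (S4) otherwise. On the other hand, in every term of the
output of $d_S$, the circle through $P$ is labeled $x$; this is (S2),
applied to a point of $o_P$. Consequently,
\begin{equation}\label{eq:Overlap}
d_{S'}d_{S''}=0\qquad\text{if }S'\cap S''\neq\emptyset.
\end{equation}

Now fix $S$, and add a kink to $\D$ at each $P\in S$, whose $0$-resolution
is the strand together with $o_P$. Consider the identity $d^2=0$ for this
larger diagram. Take the component which starts with all kinks
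$0$-resolved and all the $o_P$ labeled $x$, and ends with all kinks
$1$-resolved. By (S1), it reads
\begin{equation}\label{eq:Disjoint}
\sum_{S'\sqcup S''=S}d_{S'}d_{S''}=0.
\end{equation}
Equations~\eqref{eq:Overlap} and~\eqref{eq:Disjoint} give $\partial^2=0$.
The other assertions in (1) follow from (S2), since each short arc adds one
to the dimension and one label $x$ to the input.

For (2), take $I=J$ and $S\neq\emptyset$. By (S1), the marks in $S$ must
lie on a single circle $Z$. The short arcs all lie on its black side and
point towards it, so the map is $x_Z$, by (S3)--(S5). The sum of
$\prod_{P\in S}u_P$ over the non-empty sets of marks on $Z$ is $1+w(Z)$.

For (3), let $P$ and $P'$ lie on the same edge. Their short arcs form a
pair of type $E$, and they form equivalent pairs with any third arc. Hence
$$d_{S\cup\{P\}}=d_{S\cup\{P'\}}=d_{S\cup\{P,P'\}}$$
for every $S$ containing neither. Finally,
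$u_P+u_{P'}+u_Pu_{P'}=1+T_PT_{P'}$.
\end{proof}

\subsection{Ladybugs}\label{subsec:Ladybug}
Consider a ladybug with arcs $\gamma_1,\gamma_2$. Their endpoints cut the
circle into four segments $e_0,e_1,e_2,e_3$, in cyclic order, and we regard
$e_0$ as distinguished. Surgery along $\gamma_i$ gives two circles. Let
$Z_i$ be the one which does not contain $e_0$. After numbering the arcs
suitably, $Z_1=e_1\cup e_2$ and $Z_2=e_2\cup e_3$.

The ladybug is the $00$-resolution of a two-crossing diagram of the
two-component unlink. The components of that unlink are $e_0\cup e_2$ and
$e_1\cup e_3$, and one of them lies over the other.

Suppose that the ladybug is marked, that its circle is labeled $x$, and
that $1+w(Z_1)$ and $1+w(Z_2)$ are invertible. We will need the sum of
three terms. The first is the coefficient of $x\mapsto x$ across the
square. The other two are zigzags, one for each $i$: split along $\gamma_i$,
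invert the component of $\partial$ which changes the label of $Z_i$ from
$1$ to $x$, and merge along the other arc.

\begin{lemma}\label{lem:Ladybug}
The sum of these terms is $f_\kappa(w(Z_1),w(Z_2))$, where
$$f_\kappa(s,t)=\frac1{1+s}+\frac1{1+t}+\kappa .$$
The constant $\kappa\in\F$ depends only on whether $e_0$ lies on the over
or the under component, and it takes different values in the two cases.
\end{lemma}

\begin{proof}
No short arcs contribute when the only active circle is labeled $x$. So the
direct term is $\lambda$, and each split is $x\mapsto x\otimes x$.

In the merge, $Z_i$ is labeled $1$ and the other circle is labeled $x$, so
only marks on $Z_i$ can contribute. Let $\gamma$ be the merging arc. Set
$\epsilon_i=1$ if $\gamma$ forms a pair of type $E$ with a short arc on
$Z_i$, and $\epsilon_i=0$ otherwise. The coefficient of the merge is
$1+\epsilon_i(1+w(Z_i))$. Dividing by $1+w(Z_i)$ and adding, we obtain the
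stated formula, with $\kappa=\lambda+\epsilon_1+\epsilon_2$.

By (S1) and (S5), there is a universal constant $c\in\F$ such that
$$\epsilon_i=[\gamma\text{ points towards }Z_i]
+c\,[\gamma\text{ lies in a white region}],$$
where a bracket is $1$ or $0$ according as its statement is true or false.
Exactly one of $\gamma_1,\gamma_2$ lies in a white region, so $\kappa$ does
not depend on the coloring. Reversing one arc changes $\lambda$ and exactly
one $\epsilon_i$, so $\kappa$ does not depend on the orientations of the
arcs.

Next, replace $e_0$ by an adjacent segment, separated from it by an
endpoint of $\gamma_i$. This exchanges the roles of the two circles
obtained by surgery along $\gamma_i$, and does not affect the other
surgery. Thus it changes $\epsilon_i$ alone, and so it changes $\kappa$.
Therefore $\kappa$ is constant on each component of the unlink, and differs
on the two. Finally, any two unoriented ladybugs are related by an
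orientation-preserving diffeomorphism of $S^2$, and such a diffeomorphism
carries the over component to the over component.
\end{proof}

From now on, we name the two sides of the projection sphere {\em upper} and
{\em lower} in such a way that
\begin{equation}\label{eq:Upper}
\kappa=0\quad\text{if and only if}\quad e_0\text{ lies on the upper component.}
\end{equation}
It will not matter which side this is. Note that
\begin{equation}\label{eq:Factor}
f_0(s,t)=\frac{s+t}{(1+s)(1+t)},\qquad
f_1(s,t)=\frac{1+st}{(1+s)(1+t)}.
\end{equation}

\section{Finger moves and spanning trees}\label{sec:Trees}

We now show that a weight can be carried through a crossing along the upper
strand. All local modifications below take place in a disk which misses the
basepoint and the existing marks. The coloring is unchanged outside this
disk, and the arcs at new crossings are oriented arbitrarily.

\subsection{A circle across a strand}
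Let $\D$ be a marked diagram. Form $\D^\circ$ by laying a small circle
across an edge $e$, on its upper side. The edge cuts the circle into two
halves. Put a mark of weight $T^{-1}$ on the first half, and a mark of
weight $T$ on the second.

Resolving the two new crossings, we get a decomposition of modules
$$C(\D^\circ)=C_{00}\oplus C_1\oplus C_2\oplus C_{11}.$$
The resolutions $00$ and $11$ are isotopic to $\D$. By
Proposition~\ref{prop:Twisted}(3), both $C_{00}$ and $C_{11}$ are copies of
the complex $C(\D)$. The resolution belonging to $C_i$ is isotopic to $\D$
together with a small circle $Z_i$, made of the $i$th half and the middle
part of $e$. We have $w(Z_1)=T^{-1}$ and $w(Z_2)=T$. Write
$C_i=C_i^1\oplus C_i^x$ according to the label of $Z_i$. Each of these two
summands is identified with $C(\D)$ as a module. For $a\in C(\D)$, let
$a_{00}$ and $a_i$ be its copies in $C_{00}$ and $C_i^1$.

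\begin{lemma}\label{lem:Birth}
There is a chain map $\iota\colon C(\D)\to C(\D^\circ)$ of the form
$$\iota(a)=(1+T)\,a_{00}+T\,(\phi_1a)_1+(\phi_2a)_2 .$$
Here each $\phi_i$ is diagonal in the basis of labelings, with entries in
$\F[T^{\pm1}]$ which equal $1$ at $T=1$.
\end{lemma}

\begin{proof}
It suffices to treat the case where all the weights are indeterminates. We
first compute some components of $\partial$.

Let $\phi_i$ be the component $C_{00}\to C_i^x$. Consider a contributing
configuration of dimension at least two. If it does not use the mark on
$Z_i$, then $Z_i$ is an ending circle of degree one, and (S4) forbids the
label $x$ on it. So it uses this mark, it has type $E$, and $Z_i$ is
central. Since $Z_i$ meets every dual arc, the only arcs are the splitting
arc and the short arc at this mark. Together with (S3), this shows that
$\phi_i$ is diagonal. Its entry is $1$ when the circle through $e$ is
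labeled $x$, and is $1$ or $w(Z_i)$ when that circle is labeled $1$.

Let $\psi_i$ be the component $C_i^1\to C_{11}$. The same argument applies,
with starting circles in place of ending circles. Only the merging arc and
the mark on $Z_i$ can be involved, and $\psi_i$ is diagonal.

The component $C_i^1\to C_i^x$ is the scalar $1+w(Z_i)$, by (S1) and
Proposition~\ref{prop:Twisted}(2).

A configuration contributing to the component $C_{00}\to C_{11}$ contains
the two new crossing arcs, which form a ladybug. So it does not have type
$A$, $B$ or $E$, and in particular it contains no short arcs. No third arc
is linked with either of the new arcs, and the same is true in the dual
configuration. Thus types $C$ and $D$ allow no further arcs, and this
component is the scalar $\lambda$.

Now invert $1+T$, and cancel $C_i^1$ against $C_i^x$ for $i=1,2$. What
remains is the mapping cone of the chain map
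$$N=\lambda+\sum_{i=1}^2\frac{\psi_i\phi_i}{1+w(Z_i)}
\colon C_{00}\longrightarrow C_{11}.$$
This map is multiplication by a scalar $N_1$ or $N_x$, according to the
label of the circle through $e$. The two scalars depend only on $T$ and on
the local picture. Since $e$ is on the lower side,
Lemma~\ref{lem:Ladybug} and~\eqref{eq:Factor} give
$$N_x=f_1(T^{-1},T)=0.$$
To find $N_1$, we may take $\D$ to be a single circle with one mark, of
indeterminate weight $W$. Its differential is $1\mapsto(1+W)x$. As $N$
commutes with this differential, $N_1=N_x=0$.

So $N=0$, and $C_{00}$ is a subcomplex of the complex left after
cancellation. Its inclusion into $C(\D^\circ)$ is the chain map
$$a\longmapsto a_{00}+\frac{(\phi_1a)_1}{1+T^{-1}}+\frac{(\phi_2a)_2}{1+T}.$$
Multiplying by $1+T$ gives $\iota$. This has Laurent polynomial
coefficients, so it is a chain map before $1+T$ is inverted.
\end{proof}

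\subsection{Moving marks}
In this subsection, the ground ring is a local $\F$-algebra $\Loc$ with
maximal ideal $\mathfrak m$, and all weights lie in $1+\mathfrak m$.

\begin{prop}\label{prop:Finger}
Let $\D'$ be obtained from a marked diagram $\D$ by a second Reidemeister
move, which pushes a finger of a strand $s$ across a strand $e$, on the
upper side. Put a mark of weight $T$ on the tip of the finger, and a mark
of weight $T^{-1}$ on $s$ just before the first new crossing. Then $C(\D)$
and $C(\D')$ are homotopy equivalent as $\delta$-graded complexes, and so
are their reduced subcomplexes.
\end{prop}

\begin{proof}
Form $\D^\circ$ as above, with the first half of the small circle facing
$s$. Then $\D'$ is obtained from $\D^\circ$ by a band from this half to $s$,
attached on the appropriate side of the mark $T^{-1}$. Hence $\D^\circ$ and
$\D'$ are the $0$- and $1$-resolutions of one extra crossing in a larger
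marked diagram. The off-diagonal block of the differential for that diagram
is a chain map $G\colon C(\D^\circ)\to C(\D')$. The composite $G\iota$ is
homogeneous, and it preserves the reduced subcomplexes.

These are bounded complexes of finitely generated free modules over a local
ring. So it is enough to show that $G\iota$ is a quasi-isomorphism modulo
$\mathfrak m$. Modulo $\mathfrak m$ the marks disappear, and
$\iota(a)=a_1+a_2$.

Decompose $C(\D')=C'_{00}\oplus C'_1\oplus C'_2\oplus C'_{11}$ as before.
Here $C'_1=C(\D)$, with its $\delta$-grading, because the band absorbs
$Z_1$ into $s$. The circle $Z_2$ is still present in $C'_2$. As in the
proof of Lemma~\ref{lem:Birth}, the components
$$C'_{00}\longrightarrow (C_2')^x\qquad\text{and}\qquad
(C_2')^1\longrightarrow C'_{11}$$
are identity maps. Thus $\mathcal A=(C_2')^1\oplus C'_{11}$ is an acyclic
subcomplex, and the inclusion of $C_1'$ into $C(\D')/\mathcal A$ is a
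quasi-isomorphism.

We have $G(a_2)\in\mathcal A$, since $Z_2$ is inactive in any configuration
which does not end in the resolution $11$. In a configuration contributing
to $G(a_1)$ and ending in $C_1'$, the circle $Z_1$ has degree one and label
$1$. By (S4), the band is its only arc. So $G(a_1)$ is the copy of $a$ in
$C_1'$, plus an element of $C'_{11}$. Modulo $\mathcal A$, therefore,
$G\iota$ is the inclusion of $C_1'$. The same argument applies to the
reduced subcomplexes.
\end{proof}

\begin{cor}\label{cor:Move}
Adding marks of weights $T$ and $T^{-1}$ to the upper strand at a crossing,
one on each side of the crossing, does not change the $\delta$-graded
homotopy type of the complex or of its reduced subcomplex.
\end{cor}

\begin{proof}
Let $s$ be the upper strand and $e$ the lower one. Just before the
crossing, push a finger of $s$ across $e$, with marks as in
Proposition~\ref{prop:Finger}. Now $s$ passes across $e$ three times in
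succession. The mark $T^{-1}$ precedes the first crossing, and the mark $T$
lies between the first and the second. The second and third crossings bound
an unmarked bigon. Remove it, using Proposition~\ref{prop:Finger} with
weight $1$. The result is the original diagram with the two marks added,
provided that the arc at the first crossing was oriented like the arc at
the original one.
\end{proof}

\subsection{Spanning trees}
We will twice use the following standard consequence of homological
perturbation. Let $X=\bigoplus_{I\in\{0,1\}^n}X_I$ be a complex whose
differential has components $\partial_{IJ}\colon X_I\to X_J$ only for
$I\leq J$. Suppose that each $(X_I,\partial_{II})$ deformation retracts
onto its homology $H_I$, with inclusion $i_I$ and projection $\pi_I$. Then
$X$ is homotopy equivalent to $\bigoplus_I H_I$, with a differential which
has components only for $I<J$ and respects any gradings present. Suppose
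that $I<J$ span a square whose intermediate vertices $K_1,K_2$ are
contractible, with contractions $h_1,h_2$. Then the component from $H_I$ to
$H_J$ is
\begin{equation}\label{eq:Zigzag}
\pi_J\Big(\partial_{IJ}+\sum_{j=1}^2
\partial_{K_jJ}\,h_j\,\partial_{IK_j}\Big)i_I ,
\end{equation}
and it does not depend on the contractions.

Let $\D$ be a connected, unmarked diagram, and let
$\K=\F(T_1,\dots,T_n)$. At the crossing $c$, let $P_c$ and $P_c'$ be points
of the upper strand on either side of the crossing. The {\em standard
marking} gives $P_c$ the weight $T_c$ and $P'_c$ the weight $T_c^{-1}$.

Call $I$ a {\em tree} if $\D_I$ is a single circle. Such resolutions
correspond to the spanning trees of the black graph. If $I$ is not a tree,
then
\begin{equation}\label{eq:Generic}
w(Z)\neq1\qquad\text{for every circle $Z$ of $\D_I$.}
\end{equation}
Indeed, since $\D$ is connected, there is a crossing $c$ at which $Z$
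contains just one of the two smoothing arcs. Then $Z$ contains just one of
$P_c,P_c'$, and $T_c$ occurs in $w(Z)$ with exponent $\pm1$.

If $I<J$ are trees with $|J|=|I|+2$, then $\Conf(I,J)$ is a ladybug. We
take $e_0$ to be the segment containing $p$. This determines $Z_1$, $Z_2$
and $\kappa$.

\begin{defn}
Let $\Tree(\D)$ be the $\K$-vector space with basis the trees, graded by
$\delta(I)=(n_+-|I|)/2$. Define
$$\Delta I=\sum_{J}f_\kappa\big(w(Z_1),w(Z_2)\big)\,J,$$
where the sum is over the trees $J>I$ with $|J|=|I|+2$.
\end{defn}

This is the differential of Baldwin, Ozsv\'ath and Szab\'o (see~\cite{KK}),
for a particular choice of weights.

\begin{theorem}\label{thm:Trees}
For every connected diagram $\D$ of $L$, we have $\Delta^2=0$, and there is
a $\delta$-graded isomorphism
$$H_*(\Tree(\D),\Delta)\cong\Sz(L)\otimes\K .$$
\end{theorem}

\begin{proof}
Let $\Loc\subset\K$ be the localization of $\F[T_1,\dots,T_n]$ at
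$T_1=\dots=T_n=1$. Apply Corollary~\ref{cor:Move} over $\Loc$ at each
crossing in turn, and then tensor with $\K$. This shows that the reduced
complex of the standard marking has homology $\Sz(L)\otimes\K$.

By Proposition~\ref{prop:Twisted}(2), the part of this complex at a vertex
$I$ is the tensor product of the complexes
$\K\xrightarrow{\,1+w(Z)\,}\K$ over the circles $Z$ not containing $p$. It
is one-dimensional if $I$ is a tree, and it is contractible otherwise,
by~\eqref{eq:Generic}. So the complex is homotopy equivalent to one on
$\Tree(\D)$. The new differential lowers $\delta$ by one, so it has
components only for $I<J$ with $|J|=|I|+2$. These are given
by~\eqref{eq:Zigzag}, which was evaluated in Lemma~\ref{lem:Ladybug}.
\end{proof}

\section{The twisted link surgeries spectral sequence}\label{sec:Floer}

We turn to Floer homology. In this section, we assume that the resolution
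$0=(0,\dots,0)$ is a tree. In particular, $\D$ is connected, and $|I|$ is
even for every tree $I$.

\subsection{The twisted cube}
We recall the setting of~\cite[Sections 2, 4 and 6]{OS}. The crossings of
$\D$ determine a framed link in $Y=-\Sigma(L)$. For
$I\in\{0,1,\infty\}^n$, the corresponding surgery $Y_I$ is the double-cover
branched along $\D_I$, where $\infty$ means that the crossing is retained.

There is an admissible pointed multi-diagram
$(\mathcal S,\alpha,\{\eta(I)\},z)$ in which $(\alpha,\eta(I))$ represents
$Y_I$. For each crossing $c$, the surface $\mathcal S$ contains a punctured
torus with three curves $\mu_c^0,\mu_c^1,\mu_c^\infty$, any two of which
meet once. The tuple $\eta(I)$ consists of small translates of the curves
$\mu_c^{I_c}$, and of some further curves which are independent of $I$ and
miss these tori. For $I<J$, let $\Theta_{IJ}$ be the top generator for the
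pair $(\eta(I),\eta(J))$. All polygons below have $n_z=0$.

Let $\Lambda$ and $\Lambda_I$ be the subgroups of $H_1(\mathcal S;\Z)$
spanned by $\alpha$ and $\eta(I)$. They are primitive and isotropic.
Taking the $\alpha$-boundary of a periodic domain identifies $H_2(Y_I;\Z)$
with $\Lambda\cap\Lambda_I$. If $I$ is a tree, then $Y_I=S^3$ and
$H_1(\mathcal S;\Z)=\Lambda\oplus\Lambda_I$.

Let $R=\F[\Lambda]$, with basis $\{e^a\}_{a\in\Lambda}$. Join each
generator in $\T_\alpha\cap\T_{\eta(I)}$ to a fixed point of $\T_\alpha$ by
a path in $\T_\alpha$. The $\alpha$-edge of a polygon $\psi$ then closes up
to a class $a(\psi)\in H_1(\T_\alpha;\Z)=\Lambda$, which is additive under
juxtaposition. Changing the paths rescales the generators by monomials.

Let $X=\bigoplus_{I\in\{0,1\}^n}X_I$ be the link surgeries complex
of~\cite{OS} over $R$, in which each polygon $\psi$ is counted with weight
$e^{a(\psi)}$. Thus $X_I$ is the twisted Floer complex of $Y_I$. The
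component of the differential from $X_I$ to $X_J$ is a sum over chains of
immediate successors from $I$ to $J$, and counts polygons whose other
corners are the generators $\Theta$. Let $X[I,J]$ be the subquotient
complex belonging to the face $I\leq J$.

\begin{prop}\label{prop:Surgery}
Let $I'$ be obtained from $I$ by putting $\infty$ in each position where
$I$ and $J$ differ. For any commutative $R$-algebra $M$,
$$H_*(X[I,J]\otimes_R M)\cong\HFa(Y_{I'};M),$$
where the right-hand side has twisted coefficients via
$\F[H_2(Y_{I'};\Z)]\subset R\to M$.
\end{prop}

\begin{proof}
Without twisting, this is proved in~\cite[Section 4]{OS}. Apart from
homological algebra, that proof has three ingredients. The first is the
associativity relations for polygons, which persist because $a(\psi)$ is
additive. The second is a list of counts of polygons all of whose edges lie
on the $\eta$-tori, and these polygons carry no weight. The third is that
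the triangle map for a small translate of $\eta(I)$ is a quasi-isomorphism.
This holds with twisted coefficients too~\cite[Section 8]{HolDiskTwo}. So
the proof applies unchanged.
\end{proof}

The standard diagram for $\#^k(S^1\times S^2)$ shows that its twisted Floer
complex is homotopy equivalent to the tensor product of the complexes
\begin{equation}\label{eq:Koszul}
M\xrightarrow{\ 1+e^{A}\ }M,
\end{equation}
as $A$ runs through a basis of $H_2$. It is supported in the torsion
$\SpinC$ structure. We will also use the fact that a finitely generated
free complex over a local ring is contractible if it is acyclic over the
residue field.

\subsection{Circles and weights}
Over the open upper side of the projection sphere, the double-cover
branched along a resolution is trivial. Fix one of the two sheets. The
curve $\mu_c^\infty$ bounds a disk in the cover of the ball containing the
crossing $c$. It is the preimage of an arc from $P_c$ to $P_c'$ which runs
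over the upper side of that ball, parallel to the upper strand;
see~\cite[Section 2]{OS}. Orient it to run from $P_c$ to $P'_c$ in the
chosen sheet.

Let $Z$ be a circle of a resolution $\D_I$. It bounds a disk with interior
on the lower side, and the preimage of this disk is a sphere in $Y_I$.
Along $Z$, the sphere has the chosen sheet on one side and the other sheet
on the other. It meets $\mu_c^\infty$ transversely, at those of $P_c,P_c'$
which lie on $Z$. For a suitable orientation, its class
$[Z]\in\Lambda\cap\Lambda_I$ therefore satisfies
\begin{equation}\label{eq:Pairing}
[Z]\cdot\mu_c^\infty=[P_c\in Z]-[P_c'\in Z]\qquad\text{for all }c.
\end{equation}
If $\D_I$ has two circles, then the sphere is non-separating, and $[Z]$
generates $H_2(Y_I;\Z)$.

Define a ring homomorphism
$$\rho\colon R\longrightarrow\K,\qquad
\rho(e^a)=\prod_c T_c^{\,a\cdot\mu_c^\infty}.$$
By~\eqref{eq:Pairing}, $\rho(e^{[Z]})=w(Z)$ for the standard marking. By
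\eqref{eq:Generic} and~\eqref{eq:Koszul}, $X_I\otimes_\rho\K$ is acyclic
unless $I$ is a tree. On the other hand, $\rho$ is trivial on $H_2(Y;\Z)$,
because $\Lambda_{(\infty,\dots,\infty)}$ is isotropic and contains every
$\mu_c^\infty$. Proposition~\ref{prop:Surgery} now gives
\begin{equation}\label{eq:Total}
H_*(X\otimes_\rho\K)\cong\HFa(Y)\otimes\K .
\end{equation}

\subsection{Gradings and $\SpinC$ structures}
Let $I$ be a tree. Since $Y_I=S^3$, any two generators of $X_I$ are joined
by a unique domain. We can thus choose their paths so that $a=0$ on all
bigons. This fixes the paths up to a common translation by $\Lambda$. Then
$X_I$ is an untwisted complex tensored with $R$. We choose a cycle $\xi_I$
generating its homology, and a projection $\pi_I$ onto homology, both
defined over $\F$.

\begin{lemma}\label{lem:Parity}
There is a $\Z/2\Z$-grading on $X$ for which the differential is odd, and
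$\xi_I$ has degree $|I|/2$ for every tree $I$.
\end{lemma}

\begin{proof}
Orient the curves so that translates are coherently oriented, and so that
$\sigma=\mu_c^0\cdot\mu_c^1$ is independent of $c$. The orientations of the
tori give $\Z/2\Z$-gradings on all the Floer complexes, for which the
product with $k+1$ inputs has degree $k+1$; see~\cite{Seidel}. The
generators $\Theta$ on the edges of the cube all have the same degree, and
this degree changes with $\sigma$. Choose $\sigma$ to make it odd. Then the
differential of $X$ is odd, and the degree of $\xi_I$ is determined by the
sign of $\T_\alpha\cdot\T_{\eta(I)}=\pm1$.

The curves of $\eta(0)$ form a basis of $H_1(\mathcal S;\Z)/\Lambda$. Let
$\ell_{cc'}$ be the coefficient of $\mu^0_{c'}$ in the expansion of
$\mu_c^1$ in this basis. The matrix $\ell$ is symmetric, because $\Lambda$
is isotropic and $\sigma$ is independent of $c$. Writing $\ell_I$ for the
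principal submatrix indexed by $\{c\mid I_c=1\}$, we have
$$\T_\alpha\cdot\T_{\eta(I)}=\det(\ell_I)\;\T_\alpha\cdot\T_{\eta(0)} .$$
If $|I|=1$, then $\D_I$ has two circles and $Y_I=S^1\times S^2$. So the
diagonal entries of $\ell$ vanish. For a tree $I$, the matrix $\ell_I$ is
thus even and unimodular. Its signature is divisible by eight, and hence
$\det(\ell_I)=(-1)^{|I|/2}$. An overall shift of the grading completes the
proof.
\end{proof}

Let $I<J$, with $I$ a tree, and let $W_{IJ}$ be the two-handle cobordism
from $Y_I$ to $Y_J$. By a {\em triangle from $I$ to $J$} we mean a homotopy
class of triangles for $(\alpha,\eta(I),\eta(J))$ with a corner at
$\Theta_{IJ}$. We recall some standard facts about these,
from~\cite[Section 8]{HolDisk} and the proof of the composition law
in~\cite{HolDiskFour}.
\begin{itemize}
\item Any generator of $X_I$ and any generator of $X_J$ are joined by a
triangle, because $H_1(\mathcal S;\Z)=\Lambda\oplus\Lambda_I$. For fixed
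generators, the values of $a(\psi)$ form a coset of
$$\Lambda\cap(\Lambda_I+\Lambda_J)\cong H_2(W_{IJ};\Z).$$
\item A triangle determines a $\SpinC$ structure $\spinc(\psi)$ on
$W_{IJ}$. If $J$ is also a tree, then $\spinc(\psi)$ depends only on
$a(\psi)$, and
$\spinc(\psi')-\spinc(\psi)=\pm\PD\big(a(\psi')-a(\psi)\big)$.
\item Juxtaposing triangles $\psi_1$ from $I$ to $K$ and $\psi_2$ from $K$
to $J$, and removing a domain with boundary on the $\eta$-curves, gives a
triangle $\psi$ from $I$ to $J$. It satisfies
$a(\psi)=a(\psi_1)+a(\psi_2)$, and $\spinc(\psi)$ restricts to
$\spinc(\psi_1)$ and $\spinc(\psi_2)$.
\end{itemize}

For a tree $I\neq0$, the cobordism $W_{0I}$ is obtained by attaching
two-handles to $S^3$. Each has framing zero, since by itself it produces
$S^1\times S^2$. So $W_{0I}$ has a unique $\SpinC$ structure with $c_1=0$.
We translate the paths for $X_I$ so that the triangles from $0$ to $I$
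representing this structure have $a=0$. With this normalization,
\begin{equation}\label{eq:Chern}
c_1(\spinc(\psi))=\pm2\,\PD(a(\psi))
\end{equation}
for every triangle $\psi$ between trees $I<J$. For $I=0$, this is
immediate. In general, juxtapose $\psi$ with a triangle from $0$ to $I$
having $a=0$, apply the formula on $W_{0J}=W_{0I}\cup_{S^3}W_{IJ}$, and
restrict to $W_{IJ}$.

\subsection{The first differential}
Let $I<J$ be trees with $|J|=|I|+2$, differing at the crossings $c_1,c_2$.
Let $K_1,K_2$ be the intermediate vertices, where $K_j$ changes $c_j$ and
contains the circle $Z_j$ of Subsection~\ref{subsec:Ladybug}. Put
$A_j=[Z_j]$. Over the fraction field of $R$, both $X_{K_j}$ are
contractible. So~\eqref{eq:Zigzag} takes $\xi_I$ to $f\cdot\xi_J$, for some
element $f$ of that field.

\begin{prop}\label{prop:First}
We have $f=f_\kappa(e^{A_1},e^{A_2})$, with $\kappa$ as
in~\eqref{eq:Upper}.
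\end{prop}

\begin{proof}
We find $f$ up to a monomial from its zeros and poles, and then show that
the monomial is $1$.

{\em The homology of the square.}
The group $\Lambda\cap(\Lambda_I+\Lambda_J)$ maps isomorphically onto
$(\Lambda_I+\Lambda_J)/\Lambda_I$, which has basis
$\mu^1_{c_1},\mu^1_{c_2}$. The $j$th coordinate axis is
$\Lambda\cap(\Lambda_I+\Lambda_{K_j})$. It contains the primitive subgroup
$\Lambda\cap\Lambda_{K_j}=\Z A_j$, so it equals $\Z A_j$. Thus $A_1,A_2$
form a basis of $H_2(W_{IJ};\Z)$, and they are part of a basis of
$\Lambda$. Each $A_j$ is represented in a three-manifold, so it has square
zero in $W_{IJ}$. The intersection form is unimodular, so $A_1$ and $A_2$
have intersection number $\pm1$.

Let $I'$ be as in Proposition~\ref{prop:Surgery}. Then $\D_{I'}$ is the
two-crossing diagram of the unlink, and $Y_{I'}=S^1\times S^2$. An element
of $\Lambda_I+\Lambda_J$ lies in $\Lambda_{I'}$ exactly when it pairs to
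zero with $\mu^\infty_{c_1}$ and $\mu^\infty_{c_2}$. Recall that
$Z_1=e_1\cup e_2$ and $Z_2=e_2\cup e_3$, and let $c$ be $c_1$ or $c_2$.

If $e_0$ is on the upper component, then one of $P_c,P'_c$ lies on $e_0$
and the other on $e_2$. By~\eqref{eq:Pairing}, $A_1-A_2$ pairs to zero with
$\mu_c^\infty$. If $e_0$ is on the lower component, then these points lie
on $e_1$ and $e_3$, and $A_1+A_2$ pairs to zero with $\mu_c^\infty$. Hence
$H_2(Y_{I'};\Z)$ is generated by
$$B=\begin{cases}A_1-A_2&\text{if }\kappa=0,\\
A_1+A_2&\text{if }\kappa=1.\end{cases}$$
By Proposition~\ref{prop:Surgery} and~\eqref{eq:Koszul}, the homology of
$X[I,J]$ is $R/(1+e^B)$, and that of $X_{K_j}$ is $R/(1+e^{A_j})$.

{\em Zeros and poles.}
The ring $R$ is a unique factorization domain whose units are the
monomials. The elements $1+e^{A_1}$, $1+e^{A_2}$ and $1+e^B$ generate three
distinct prime ideals. Let $\q$ be a prime of height one, with valuation
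$v_\q$, and localize $X[I,J]$ at $\q$.

If $\q$ is neither $(1+e^{A_1})$ nor $(1+e^{A_2})$, then both $X_{K_j}$
become contractible. So $X[I,J]$ reduces to
$R_\q\xrightarrow{\,f\,}R_\q$. Comparing homologies gives $f\neq0$ and
$v_\q(f)=v_\q(1+e^B)$.

If $\q=(1+e^{A_j})$, then the localized square is acyclic. The spectral
sequence of its filtration by height has first page
$$R_\q\longrightarrow R_\q/\q R_\q\longrightarrow R_\q .$$
The second map vanishes, since its source is torsion. So the first map is
onto, and the next differential is an isomorphism $\q R_\q\to R_\q$.
Passing to the fraction field shows that this differential is
multiplication by $f$. Hence $v_\q(f)=-1$.

It follows that $f$ is a monomial times
$(1+e^B)/\big((1+e^{A_1})(1+e^{A_2})\big)$. By~\eqref{eq:Factor},
$$f=e^m\,f_\kappa(e^{A_1},e^{A_2})\qquad\text{for some }m\in\Lambda .$$

{\em The monomial.}
Let $X^t_{K_1}$ be the summand of $X_{K_1}$ in the torsion $\SpinC$
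structure. The paths for its generators do not affect $f$. Since
$\Lambda\cap(\Lambda_I+\Lambda_{K_1})=\Z A_1$, we may choose them so that
all triangles from $I$ to these generators have $a\in\Z A_1$. By
juxtaposition, all bigons between these generators then have
$a\in\Z A_1$ as well.

Let $\psi_2$ be a triangle from one of these generators to $J$. Juxtapose
it with a triangle from $I$, to obtain a triangle $\psi$ from $I$ to $J$.
The restriction of $\spinc(\psi)$ to $Y_{K_1}$ is torsion, so
$\langle c_1(\spinc(\psi)),A_1\rangle=0$. By~\eqref{eq:Chern}, $a(\psi)$ is
orthogonal to $A_1$ in $H_2(W_{IJ};\Z)$. Thus $a(\psi)\in\Z A_1$, and
therefore $a(\psi_2)\in\Z A_1$.

We have shown that $X^t_{K_1}$, and the maps into and out of it which occur
in~\eqref{eq:Zigzag}, are defined over $\F[e^{\pm A_1}]$. We can choose its
contraction over $\F(e^{A_1})$. The zigzag through $X^t_{K_1}$ then
contributes an element $g\in\F(e^{A_1})$ to $f$.

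Let $\q=(1+e^{A_1})$. The other summands of $X_{K_1}$, and the whole of
$X_{K_2}$, are contractible over $R_\q$. Consequently $f-g\in R_\q$.
Multiply by $1+e^{A_1}$ and pass to the residue field of $R_\q$, which is
the fraction field of $\F[\Lambda/\Z A_1]$. The element $(1+e^{A_1})f$
becomes $e^m$, while $(1+e^{A_1})g$ becomes a constant in $\F$. Hence
$m\in\Z A_1$. The same argument with $K_2$ gives $m\in\Z A_2$, and so
$m=0$.
\end{proof}

\section{The spectral sequence from Szab\'o's homology}\label{sec:Final}

We can now give the chain-level form of Theorem~\ref{thm:Main}.

\begin{theorem}\label{thm:Precise}
Let $\D$ be a pointed diagram of $L$ whose all-$0$ resolution is connected.
There is a differential on $\Tree(\D)$ of the form
$$\Delta_1+\Delta_3+\Delta_5+\cdots,$$
where $\Delta_r$ lowers $\delta$ by $r$ and $\Delta_1=\Delta$, whose
homology is $\HFa(-\Sigma(L))\otimes\K$. The homology of $\Delta_1$ alone
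is $\Sz(L)\otimes\K$.
\end{theorem}

\begin{proof}
Localize $X$ at the prime ideal $\ker\rho$. If $I$ is not a tree, then
$X_I\otimes_\rho\K$ is acyclic, so the localization of $X_I$ is
contractible. If $I$ is a tree, then $X_I$ retracts onto the span of
$\xi_I$. Apply homological perturbation over this local ring, and then
tensor with $\K$. We obtain a differential on $\Tree(\D)$, with components
only for $I<J$, whose homology is given by~\eqref{eq:Total}.

The component from $I$ to $J$ lowers $\delta$ by $r=(|J|-|I|)/2$. By
Lemma~\ref{lem:Parity}, it vanishes unless $r$ is odd. For $r=1$, it is
$$\rho\big(f_\kappa(e^{[Z_1]},e^{[Z_2]})\big)
=f_\kappa\big(w(Z_1),w(Z_2)\big),$$
by Proposition~\ref{prop:First}. So $\Delta_1=\Delta$, and the last
assertion is Theorem~\ref{thm:Trees}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
We first find a diagram whose all-$0$ resolution is connected. Suppose that
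this resolution has more than one circle. Then some face of the diagram is
bordered by edges belonging to two different circles. This is clear for a
disconnected diagram; for a connected one, use a corner at a crossing where
two different circles meet. A second Reidemeister move between these edges
replaces the two circles by their band sum. After finitely many such moves,
one circle remains.

Now filter the complex of Theorem~\ref{thm:Precise} by $\delta$. The
associated spectral sequence has $(E^1,d^1)=(\Tree(\D),\Delta)$. So
$E^2\cong\Sz(L)\otimes\K$, and $d^r$ lowers $\delta$ by $r$. The total
differential changes the parity of $|I|/2$, so $d^r=0$ for even $r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Rank}]
The first inequality is part of~\eqref{eq:OS}. The second follows from
Theorem~\ref{thm:Main}, since the rank of $\HFa$ is unchanged by reversing
orientation. The third comes from Szab\'o's spectral sequence.
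\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Width}]
Under the hypothesis, $d^r=0$ for all odd $r\geq3$. So the spectral
sequence collapses at $E^2$, and the two groups have the same rank.

The $\delta$-support of $\Sz(L)$ is contained in that of $\Kh(L)$, which
gives the statement about Khovanov homology. For the last statement, let
$\D$ be a connected diagram whose all-$0$ and all-$1$ resolutions have
$s_0$ and $s_1$ circles. Its Turaev genus is $g=(n+2-s_0-s_1)/2$. Changing
one smoothing changes the number of circles by one, so every tree satisfies
$$s_0-1\leq|I|\leq n-s_1+1 .$$
The $\delta$-gradings of any two trees therefore differ by at most $g$. By
Theorem~\ref{thm:Trees}, the hypothesis holds when $g\leq2$.
\end{proof}

\end{document}
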